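\documentclass[12pt]{amsart}
\usepackage{amssymb,esint}
\calclayout
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title[Reduction to the borderline case]{Poincar\'e inequalities on subsets of Euclidean space:\ reduction to the borderline case}
\author{Claude}
\date{Autonomous unpublished manuscript}

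\begin{document}

\begin{abstract}
We prove that a doubling measure on a closed subset of Euclidean space satisfies a $p$-Poincar\'e inequality, $1<p<\infty$, if and only if it is a Muckenhoupt $A_p$ weight times a doubling measure that satisfies a $1$-Poincar\'e inequality. In particular, the class of closed sets that carry a Poincar\'e inequality does not depend on the exponent, and is described by relative isoperimetry.

The proof represents Poincar\'e inequalities by flows. We show that new flows are needed only on a Carleson family of locations and scales, so that a single weight can dominate all of them.

As a special case, the non-self-similar Sierpi\'nski sponges of positive measure all satisfy a $1$-Poincar\'e inequality after a change of weight, including those for which Lebesgue measure fails it.
\end{abstract}

\maketitle

\section{Introduction}

A measure satisfies a $p$-Poincar\'e inequality, as introduced in \cite{HK}, when the oscillation of a function on each ball is controlled by the $L^p$ average of its gradient. The condition becomes stronger as $p$ decreases. The borderline case $p=1$ has a geometric meaning: Korte and Lahti \cite{KL} showed that it is equivalent to a relative isoperimetric inequality.

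For subsets of Euclidean space with Lebesgue measure, the cases $p=1$ and $p>1$ differ. Mackay, Tyson, and Wildrick \cite{MTW} considered carpets formed by removing, at step $k$, central squares of relative size $1/n_k$. These satisfy a $p$-Poincar\'e inequality for $p>1$ exactly when $\sum n_k^{-2}<\infty$, but for $p=1$ exactly when $\sum n_k^{-1}<\infty$. Eriksson-Bique and Gong extended the sufficient conditions to all dimensions and to general obstacles, in \cite{EG1} for $p>1$ and in \cite{EG2} for $p=1$. The two papers use different methods, and the second needs an additional hypothesis on the projections of the obstacles.

In this paper we show that the entire difference between the two cases is a Muckenhoupt weight. This holds for every closed subset of $\R^N$ and every doubling measure on it, with no assumption on how the set was formed or on its dimension.

\subsection{Subsets and weights}

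Throughout, $X\subset\R^N$ is a closed set with at least two points, equipped with the Euclidean distance. Balls are taken in $X$, and a doubling measure on $X$ is positive and finite on each of them. Poincar\'e inequalities are recalled in Definition \ref{def:PI}. We write $p'=p/(p-1)$.

\begin{definition}
Let $\mu$ be a doubling measure on $X$ and let $w$ be a locally integrable function that is positive almost everywhere. We write $w\in A_1(\mu)$, respectively $w\in A_p(\mu)$ for $1<p<\infty$, if there is a constant $C$ such that every ball $B$ satisfies
\[
\fint_B w\,d\mu\le C\essinf_B w,\quad\text{respectively}\quad
\fint_B w\,d\mu\,\Big(\fint_B w^{1-p'}d\mu\Big)^{p-1}\le C.
\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\mu$ be a doubling measure on a closed set $X\subset\R^N$, and let $1<p<\infty$. The following are quantitatively equivalent.
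\begin{enumerate}
\item The measure $\mu$ satisfies a $p$-Poincar\'e inequality.
\item There is $u\in A_1(\mu)$ such that the measure $u^{1-1/p}\mu$ is doubling and satisfies a $1$-Poincar\'e inequality.
\item We have $\mu=w\nu$, where $\nu$ is a doubling measure on $X$ that satisfies a $1$-Poincar\'e inequality, and $w\in A_p(\nu)$.
\end{enumerate}
\end{theorem}

The question of which sets carry a Poincar\'e inequality therefore has the same answer for every exponent. Below, $\mathcal H_\nu$ is the codimension-one Hausdorff measure, built from the gauge $\nu(B(x,r))/r$, and $\partial_X$ is the boundary relative to $X$.

\begin{corollary}\label{cor:iso}
For a closed set $X\subset\R^N$, the following are equivalent.
\begin{enumerate}
\item Some doubling measure on $X$ satisfies a $p$-Poincar\'e inequality for some $p<\infty$.
\item Some doubling measure on $X$ satisfies a $1$-Poincar\'e inequality.
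\item There are a doubling measure $\nu$ on $X$ and constants $C,\Lambda$ such that
\[
\min\{\nu(B\cap E),\nu(B\setminus E)\}\le Cr\,\mathcal H_\nu(\Lambda B\cap\partial_XE)
\]
for all balls $B=B(x,r)$ and all Borel sets $E\subset X$.
\end{enumerate}
\end{corollary}

\begin{remark}[Previous results]
The implication (3)$\Rightarrow$(1) in Theorem \ref{thm:main} is known, see J.~Bj\"orn \cite{Bj}. The content of the theorem is the converse. On the real line, the doubling measures with a $p$-Poincar\'e inequality are exactly the $A_p$ weights \cite{BBK}. There (3) holds with $\nu$ equal to Lebesgue measure, and (2) is a relative of Jones' factorization theorem \cite{Jo}. In higher dimensions the $p$-admissible weights of \cite{HKM} need not be $A_p$ weights for Lebesgue measure, and the theorem appears to be new even for $X=\R^N$. For a general closed set there is no candidate for $\nu$ to start from.

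Two other kinds of improvement were known. Keith and Zhong \cite{KZ} lower the exponent by a small amount and keep the measure; we use their theorem. By \cite{Ch,DMR}, a measure as in (1) is rectifiable, so that it looks Euclidean after blowing up at almost every point. Such infinitesimal information does not give a Poincar\'e inequality on $X$ itself. For recent work on planar sets with a $1$-Poincar\'e inequality, see \cite{GR}.
\end{remark}

\begin{remark}[Necessity of conditions]
The weight cannot be omitted, by the examples of \cite{MTW}. The theorem applies to any complete metric space that embeds bi-Lipschitzly in some $\R^N$, but it fails for general metric spaces. Both points are discussed in Appendix \ref{app:examples}. The theorem does not decide whether a prescribed measure, such as Lebesgue measure, satisfies the borderline inequality on a given set.
\end{remark}

\subsection{Sharing flows between scales}

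By duality, a $q$-Poincar\'e inequality provides in each ball a vector field with density in $L^{q'}$ that carries mass from one part of the ball to another. For $q=1$ these fields are bounded; compare \cite{DEKS,FO}. To make $h\mu$ satisfy a $1$-Poincar\'e inequality, we thus need one function $h$ that dominates the suitably normalized fields of all balls. If the fields are chosen separately at each scale, there is no reason for their supremum to be finite.

We show that a Carleson family of fields suffices. On most smaller balls, a field chosen at one scale has nearly constant averages, and so translates $\mu$ along a fixed vector. A stopping time argument ensures that these vectors generate all chords of $X$ in the ball, up to a small error. The error concerns only smaller scales and can be absorbed. The result is stronger than Theorem \ref{thm:main}, in that $h$ can also be made to dominate a given function.

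\begin{theorem}\label{thm:majorant}
Let $\mu$ be a doubling measure on a closed set $X\subset\R^N$ that satisfies a $q$-Poincar\'e inequality, where $1<q<\infty$, and let $1<\tau<q'$. For every nonnegative $h_0\in L^{q'}(\mu)$ with $\|h_0\|_{q'}>0$ there is a function $h\ge h_0$ such that
\[
\|h\|_{q'}\le2\|h_0\|_{q'},\qquad h^\tau\in A_1(\mu),
\]
and $h\mu$ is doubling and satisfies a $1$-Poincar\'e inequality. All constants depend only on $N$, $q$, $\tau$, and the doubling and Poincar\'e constants of $\mu$.
\end{theorem}

One consequence is that Poincar\'e inequalities for different functions, on balls of different sizes, can be added inside the $L^p$ norm.

\begin{corollary}\label{cor:vector}
Let $\mu$ be a doubling measure on a closed set $X\subset\R^N$ that satisfies a $p$-Poincar\'e inequality, $1<p<\infty$. There are constants $C,\Lambda$ such that, for all balls $B_j$ of radii $r_j$ and all Lipschitz functions $f_j$ with $\mu$-averages $c_j$ on $B_j$,
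\[
\Big\|\sum_j\frac{1_{B_j}}{r_j}\fint_{B_j}|f_j-c_j|\,d\mu\Big\|_{L^p(\mu)}\le C\Big\|\sum_j1_{\Lambda B_j}\Lip f_j\Big\|_{L^p(\mu)}.
\]
\end{corollary}

The construction also shows that $X$ is nearly convex at most locations and scales.

\begin{corollary}\label{cor:UR}
Let $\mu$ be a doubling measure on a closed set $X\subset\R^N$ that satisfies a $p$-Poincar\'e inequality for some $p<\infty$. For $\delta>0$, let $\mathcal B_\delta$ be the set of $(z,r)\in X\times(0,\infty)$ such that $\dist(\frac{x+y}2,X)>\delta r$ for some $x,y\in B(z,r)$. Then
\[
\int_0^{r_0}\int_{B(x_0,r_0)}1_{\mathcal B_\delta}(z,r)\,d\mu(z)\,\frac{dr}r\le C(\delta)\,\mu(B(x_0,r_0))
\]
for all $x_0\in X$ and $r_0>0$. If $\mu$ is Ahlfors regular of integer dimension $d$, then $X$ is uniformly rectifiable.
\end{corollary}

The last statement was proved by Azzam \cite{Az} for $p\le d$. See \cite{HVV} for a result in the opposite direction.

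Several ideas in the proof come from elsewhere. The weight is produced by the iteration of Rubio de Francia \cite{RdF}. The stopping time is a corona construction in the style of David and Semmes \cite{DS}. The translation of $\mu$ by flows is a quantitative counterpart of the description of blow-ups in \cite{CKS}. Poincar\'e inequalities were obtained by iterating an estimate with a small error in \cite{EB,EG2}.

\subsection{Outline}

Section \ref{sec:prelim} collects preliminaries on Poincar\'e inequalities and dyadic cubes. In Section \ref{sec:flows} we construct the flows, select a Carleson family of them, and use them to transport averages. Section \ref{sec:proof} proves Theorem \ref{thm:majorant} and deduces the other results. Appendix \ref{app:examples} treats Sierpi\'nski sponges and non-Euclidean examples.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Notational convention:} From Section \ref{sec:dyadic} until the end of the proof of Theorem \ref{thm:majorant}, the measure $\mu$ and the exponents $q,\tau$ are as in that theorem, and $s=q'$. The letter $C$ denotes constants that depend only on $N,q,\tau$ and the doubling and Poincar\'e constants of $\mu$. We will use two small parameters, $\theta$ and $\eps$. Constants $C_\theta$ may also depend on $\theta$, and constants $C_\eps$ on both $\theta$ and $\eps$.

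\subsection{Measure theoretic preliminaries}

For $x\in X$ we put $B(x,r)=\{y\in X:|y-x|<r\}$, and $aB(x,r)=B(x,ar)$. We write $\av f_E$ for the average of $f$ over $E$ with respect to $\mu$, and $f_{E,\nu}$ for its average with respect to another measure $\nu$. For a function on $X$, put
\[
\Lip f(x)=\limsup_{X\ni y\to x}\frac{|f(y)-f(x)|}{|y-x|}.
\]
If $f$ is smooth on $\R^N$, then $\Lip f\le|\nabla f|$ on $X$.

\begin{definition}\label{def:PI}
A doubling measure $\mu$ on $X$ satisfies a {\sc $p$-Poincar\'e inequality} if there are $C_P,\lambda\ge1$ such that
\[
\fint_B|f-\av f_B|\,d\mu\le C_P\,r\Big(\fint_{\lambda B}(\Lip f)^p\,d\mu\Big)^{1/p}
\]
for all Lipschitz functions $f$ on $X$ and all balls $B$ of radius $r$.
\end{definition}

We use three standard facts, all quantitative, which hold because $X$ is complete.
\begin{itemize}
\item If a doubling measure on $X$ satisfies a Poincar\'e inequality, then $X$ is quasiconvex: any $x,y\in X$ are joined in $X$ by a curve of length at most $L|x-y|$ \cite[Theorem 8.3.2]{HKST}.
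\item To verify a $p$-Poincar\'e inequality with $p\ge1$, it suffices to treat compactly supported Lipschitz functions $f$, with $\Lip f$ replaced by an arbitrary compactly supported Lipschitz upper gradient of $f$ \cite[Theorem 2]{Ke}.
\item A $p$-Poincar\'e inequality with $p>1$ implies a $q$-Poincar\'e inequality for some $q\in(1,p)$ \cite{KZ}.
\end{itemize}
The second fact lets us work with smooth functions.

\begin{lemma}\label{lem:smooth}
Let $X$ be quasiconvex and let $\nu$ be a doubling measure on $X$. Suppose that
\begin{equation}\label{eq:smoothPI}
\int_B|f-f_{B,\nu}|\,d\nu\le C'r\int_{\Lambda B}|\nabla f|\,d\nu
\end{equation}
for all $f\in C_c^\infty(\R^N)$ and all balls $B$ of radius $r$. Then $\nu$ satisfies a $1$-Poincar\'e inequality, quantitatively.
\end{lemma}

\begin{proof}
Let $f$ be Lipschitz on $X$ with a uniformly continuous upper gradient $g$. Fix $B$ and $\delta>0$. Cover the closure of $\Lambda B$ by finitely many small open Euclidean balls $U_i$ with centers $x_i\in X$. If they are small enough, then $|g-g(x_i)|\le\delta$ on $U_i\cap X$ and, by quasiconvexity, $f$ is $L(g(x_i)+\delta)$-Lipschitz on $U_i\cap X$. Choose nonnegative $\psi_i\in C_c^\infty(U_i)$ with $\sum\psi_i=1$ near the closure of $\Lambda B$.

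Given $\delta'>0$, extend $f|_{U_i\cap X}$ to $\R^N$ with the same Lipschitz constant and mollify it. This gives smooth $f_i$ with $|\nabla f_i|\le L(g(x_i)+\delta)$ and $|f_i-f|\le\delta'$ on $U_i\cap X$. On $\Lambda B$, the function $\tilde f=\sum\psi_if_i$ satisfies $|\tilde f-f|\le\delta'$ and
\[
|\nabla\tilde f|=\Big|\sum\psi_i\nabla f_i+\sum(f_i-f)\nabla\psi_i\Big|\le L(g+2\delta)+\delta'\sum|\nabla\psi_i|.
\]
Apply \eqref{eq:smoothPI} to $\tilde f$, and let first $\delta'\to0$ and then $\delta\to0$.
\end{proof}

The next lemma compares averages for $\mu$ with averages for a weighted measure.

\begin{lemma}\label{lem:average}
Let $\nu=h\mu$ and let $B$ be a ball with $0<\av h_B\le A\essinf_Bh$. Suppose that $0\le u\le1_B$ on $X$ and $\int u\,d\mu>0$. For $f$ bounded on $B$, put $c=\int fu\,d\mu/\int u\,d\mu$. Then
\[
\int_B|f-c|\,d\nu\le\Big(1+\frac{A\mu(B)}{\int u\,d\mu}\Big)\int_B|f-f_{B,\nu}|\,d\nu.
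\]
\end{lemma}

\begin{proof}
Since $\nu(B)\le A\mu(B)h$ almost everywhere on $B$, we have
\[
\nu(B)|c-f_{B,\nu}|\le\frac{\nu(B)}{\int u\,d\mu}\int_B|f-f_{B,\nu}|\,d\mu\le\frac{A\mu(B)}{\int u\,d\mu}\int_B|f-f_{B,\nu}|\,d\nu.\qedhere
\]
\end{proof}

\subsection{Preliminaries on dyadic cubes}\label{sec:dyadic}

We use the adjacent dyadic systems of Hyt\"onen and Kairema \cite[\S4]{HyK}. These are finitely many systems, their number bounded in terms of $N$, with the following properties for an absolute constant $C_1$.
\begin{itemize}
\item Each system is a sequence of Borel partitions $\cD_k$ of $X$, $k\in\mathbb Z$, and $\cD_{k+1}$ refines $\cD_k$.
\item Each {\sc cube} $Q\in\cD_k$ has a {\sc side} $\ell(Q)=100^{-k}$ and a center $z_Q$ with
\[
B(z_Q,\ell(Q)/C_1)\subset Q\subset B_Q:=B(z_Q,C_1\ell(Q)).
\]
\item Every ball of radius $r$ is contained in a cube $Q$ of one of the systems with $r\le\ell(Q)\le C_1r$.
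\end{itemize}
Cubes from different systems or generations are regarded as distinct. For cubes, $Q'\subset Q$ means that $Q'$ is $Q$ or a descendant of $Q$ in the same system.

Fix $r_0>0$ and discard all cubes of side greater than $2\lambda C_1r_0$, so that each system has a first generation. No constant below depends on $r_0$. For each ball $B$ of radius $r\le r_0$, fix a cube $Q(B)$ with
\[
2\lambda B\subset Q(B),\qquad 2\lambda r\le\ell(Q(B))\le2\lambda C_1r.
\]
Fix also $\Lambda\ge4$, depending only on $\lambda$, such that we always have
\begin{equation}\label{eq:Lambda}
\lambda B_{Q(B)}\subset\tfrac12\Lambda B.
\end{equation}

The following is a form of the Carleson embedding theorem.

\begin{lemma}\label{lem:embedding}
Let $F_Q\ge0$ be functions on $X$, indexed by the cubes, such that
\[
\int\sup_{Q\subset Q_0}F_Q^s\,d\mu\le K\mu(Q_0)
\]
for every cube $Q_0$. Then $\|\sup_Q\av h_QF_Q\|_s\le CK^{1/s}\|h\|_s$ for all $h\ge0$.
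\end{lemma}

\begin{proof}
It suffices to treat one system. For $j\in\mathbb Z$, let $\mathcal M_j$ be the family of maximal cubes on which the average of $h$ exceeds $2^j$. Then
\[
\sup_Q(\av h_QF_Q)^s\le\sum_j2^{(j+1)s}\sum_{Q_0\in\mathcal M_j}\ \sup_{Q\subset Q_0}F_Q^s.
\]
The integral of the right side is at most $K\sum_j2^{(j+1)s}\mu(\{M_\cD h>2^j\})$, where $M_\cD$ is the dyadic maximal operator. This is at most $CK\|h\|_s^s$.
\end{proof}

\section{Flows on Euclidean subsets}\label{sec:flows}

Fix $\theta\in(0,\frac1{20}]$ and $\eps=100^{-m}$, where $m\ge1$ is an integer. We write $\cD_\eps(Q)$ for the family of cubes $R\subset Q$ with $\ell(R)=\eps\ell(Q)$. By doubling, $\mu(Q)\le C_\eps\mu(R)$ for all of them.

\subsection{Definition and existence of flows}

\begin{lemma}\label{lem:duality}
Let $B$ be a ball of radius $r$, and suppose that $|\omega|\le1_B$ and $\int\omega\,d\mu=0$. There is a vector field $\sigma\colon X\to\R^N$, vanishing outside $\lambda B$, such that $\int|\sigma|^sd\mu\le C\mu(B)$ and
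\[
\int f\omega\,d\mu=r\int\sigma\cdot\nabla f\,d\mu\qquad\text{for all }f\in C^\infty(\R^N).
\]
\end{lemma}

\begin{proof}
The $q$-Poincar\'e inequality gives
\[
\Big|\int f\omega\,d\mu\Big|\le\int_B|f-\av f_B|\,d\mu\le C_P\,r\,\mu(B)^{1/s}\|\nabla f\|_{L^q(\lambda B,\mu)}.
\]
So $\nabla f\mapsto r^{-1}\int f\omega\,d\mu$ is a well-defined bounded functional on a subspace of $L^q(\lambda B,\mu;\R^N)$. Extend it by the Hahn--Banach theorem and represent it by $\sigma$.
\end{proof}

\begin{definition}
A {\sc flow} on a cube $S$ is a vector field $\sigma\colon X\to\R^N$, vanishing outside $S$, such that $\av{|\sigma|^s}_S\le1$ and
\begin{equation}\label{eq:div}
\Big|\int\sigma\cdot\nabla\psi\,d\mu\Big|\le\frac1{\ell(S)}\int|\psi|\,d\mu\qquad\text{for all }\psi\in C_c^\infty(\R^N).
\end{equation}
\end{definition}

A cube carries a flow in each direction in which $X$ has definite width.

\begin{lemma}\label{lem:conduct}
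There is $\kappa\in(0,\frac12)$ with $1/\kappa\le C_\theta$ such that the following holds. Let $B$ be a ball of radius $r\le r_0$ and let $e$ be a unit vector. If $(y-x)\cdot e\ge\theta r$ for some $x,y\in B$, then there is a flow $\sigma$ on $Q=Q(B)$ with $\av\sigma_Q\cdot e\ge2\kappa$.
\end{lemma}

\begin{proof}
The balls $B_x=B(x,\theta r/4)$ and $B_y=B(y,\theta r/4)$ are disjoint and lie in $2B$. Put $a=\min\{\mu(B_x),\mu(B_y)\}$, so that $a\ge\mu(Q)/C_\theta$. Apply Lemma \ref{lem:duality} on $2B$ to
\[
\omega=\frac a{\mu(B_y)}1_{B_y}-\frac a{\mu(B_x)}1_{B_x}.
\]
The resulting field $\sigma$ vanishes outside $2\lambda B\subset Q$. Since $\ell(Q)\le Cr$, the field $\sigma/C$ is a flow on $Q$. Testing with $f(z)=z\cdot e$ gives $2r\int\sigma\cdot e\,d\mu\ge a\theta r/2$.
\end{proof}

We fix this $\kappa$, and call a cube $Q$ {\sc $e$-conducting} if some flow $\sigma$ on $Q$ has $\av\sigma_Q\cdot e\ge2\kappa$. Put $K=2\kappa^{-q}$.

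\subsection{A Carleson family of flows}

The next lemma says that one flow can serve many cubes.

\begin{lemma}\label{lem:trees}
For each unit vector $e$ there is a family $\cS$ of cubes, with a flow $\sigma_S$ on each $S\in\cS$ and pairwise disjoint families of cubes $\cT(S)$, called {\sc $e$-trees}, such that:
\begin{enumerate}
\item $S\in\cT(S)$, and if $Q\in\cT(S)$ then $Q\subset S$ and all cubes between $Q$ and $S$ belong to $\cT(S)$;
\item every $e$-conducting cube belongs to an $e$-tree;
\item if $Q\in\cT(S)$, then $\av{\sigma_S}_Q\cdot e>\kappa$ and $\av{|\sigma_S|^s}_Q\le K$;
\item $\sum_{S\in\cS,\,S\subset Q_0}\mu(S)\le K\mu(Q_0)$ for every cube $Q_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in each system separately. Begin with the maximal $e$-conducting cubes $S$. On each, choose a flow $\sigma_S$ with $\av{\sigma_S}_S\cdot e\ge2\kappa$. The {\sc stopping cubes} of $S$ are the maximal cubes $Q\subset S$ for which one of the inequalities in (3) fails. They are proper descendants of $S$. Let $\cT(S)$ consist of the cubes $Q\subset S$ that are not contained in a stopping cube. Now repeat the construction with the maximal $e$-conducting cubes contained in each stopping cube, and continue. Each cube has finitely many ancestors, so (1)--(3) hold.

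For (4), let $E(S)$ be the set of points of $S$ that lie in no stopping cube of $S$. Let $U$ be the union of the stopping cubes with $\av{|\sigma_S|^s}_Q>K$, so that $\mu(U)\le\mu(S)/K$. On the other stopping cubes the average of $\sigma_S\cdot e$ is at most $\kappa$. By H\"older's inequality,
\[
2\kappa\mu(S)\le\int_S\sigma_S\cdot e\,d\mu\le\kappa\mu(S)+\mu(S)^{1/s}\mu(E(S)\cup U)^{1/q}.
\]
Hence $\mu(E(S)\cup U)\ge\kappa^q\mu(S)=2\mu(S)/K$, and so $\mu(E(S))\ge\mu(S)/K$. Within one system the sets $E(S)$ are pairwise disjoint, which gives (4).
\end{proof}

Since the sphere is compact, finitely many directions will be enough. Put $\beta=\min\{\theta/2,\kappa/(2K)\}$ and fix a $\beta$-dense subset $\cN$ of the unit sphere, with at most $C_\theta$ elements. Apply Lemma \ref{lem:trees} to each $e\in\cN$.

Let $\cN(Q)$ be the set of $e\in\cN$ such that $Q$ lies in an $e$-tree. For such $e$, denote the top of that tree by $S^e_Q$ and its flow by $\sigma^e_Q$. Put
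\[
W_Q=1_Q\Big(1+\sum_{e\in\cN(Q)}|\sigma^e_Q|\Big).
\]
None of these objects depends on $\eps$.

\begin{definition}
A cube $Q$ is {\sc stable} if, for all $e\in\cN(Q)$ and all $R\in\cD_\eps(Q)$,
\begin{equation}\label{eq:stable}
\ell(Q)\le\eps\,\ell(S^e_Q)\qquad\text{and}\qquad|\av{\sigma^e_Q}_R-\av{\sigma^e_Q}_Q|\le\eps.
\end{equation}
Otherwise it is {\sc unstable}.
\end{definition}

\begin{lemma}\label{lem:packing}
For every cube $Q_0$,
\[
\int\sup_{Q\subset Q_0}W_Q^s\,d\mu\le C_\theta\mu(Q_0)\qquad\text{and}\qquad\sum_{Q\subset Q_0,\ Q\text{ unstable}}\mu(Q)\le C_\eps\mu(Q_0).
\]
\end{lemma}

\begin{proof}
It suffices to treat one $e\in\cN$. Consider an $e$-tree $\cT(S)$ that contains a cube $Q\subset Q_0$. Either $S\subset Q_0$, or this is the unique $e$-tree that contains $Q_0$. Put $P=S$ in the first case and $P=Q_0$ in the second. In both cases $P\in\cT(S)$, and by Lemma \ref{lem:trees}(4) the sum of $\mu(P)$ over all such trees is at most $(K+1)\mu(Q_0)$. Since $\int_P|\sigma_S|^sd\mu\le K\mu(P)$, the first estimate follows.

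For the second, it is enough to show that the cubes $Q\subset P$ in $\cT(S)$ that fail \eqref{eq:stable} for $e$ have total measure at most $C_\eps\mu(P)$. Those failing the first condition lie in at most $m$ generations, and contribute at most $m\mu(P)$.

For the others, let $\sigma'$ be equal to $\sigma_S$ on $P\cap\{|\sigma_S|\le H\}$ and to zero elsewhere. If $Q\subset P$ lies in $\cT(S)$, then $\av{|\sigma_S-\sigma'|}_Q\le KH^{1-s}$. We can therefore choose $H\le C_\eps$ so that $|\sigma_S-\sigma'|$ has average at most $\eps/4$ on every such $Q$ and on every $R\in\cD_\eps(Q)$. If $Q\in\cD_k$ fails the second condition, then $|\av{\sigma'}_R-\av{\sigma'}_Q|\ge\eps/2$ for some $R\in\cD_\eps(Q)$. It follows that
\[
\mu(Q)\le C_\eps\int_Q|\mathbb E_{k+m}\sigma'-\mathbb E_k\sigma'|^2\,d\mu,
\]
where $\mathbb E_k$ is the conditional expectation with respect to $\cD_k$. By the orthogonality of martingale differences,
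\[
\sum_k\|\mathbb E_{k+m}\sigma'-\mathbb E_k\sigma'\|_2^2\le m\|\sigma'\|_2^2\le mH^2\mu(P).\qedhere
\]
\end{proof}

\subsection{Transport along chords}

In a stable cube, every chord of $X$ is close to the mean velocity of a combination of the selected flows.

\begin{lemma}\label{lem:chord}
Let $B$ be a ball of radius $r\le r_0$ such that $Q=Q(B)$ is stable, and let $x,y\in B$. There are $v\in\R^N$ and a vector field $\sigma\in L^s(\mu;\R^N)$ such that:
\begin{enumerate}
\item $|x+rv-y|\le2\theta r$;
\item $|\sigma|+|v|\le C_\theta W_Q$ on $Q$;
\item $|\int\sigma\cdot\nabla\psi\,d\mu|\le C_\theta\eps r^{-1}\int|\psi|\,d\mu$ for all $\psi\in C_c^\infty(\R^N)$;
\item $|\av\sigma_R-v|\le C_\theta\eps$ for all $R\in\cD_\eps(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b=(y-x)/r$, so that $|b|\le2$. For $e\in\cN(Q)$ put $v_e=\av{\sigma^e_Q}_Q$. By Lemma \ref{lem:trees}(3) we have $v_e\cdot e>\kappa$ and $|v_e|\le K$. We claim that $b$ is within distance $2\theta$ of the compact convex set
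\[
\Big\{\sum_{e\in\cN(Q)}a_ev_e:\ \sum|a_e|\le4/\kappa\Big\}.
\]
If not, there is a unit vector $\xi$ with
\[
b\cdot\xi>2\theta+\frac4\kappa\max_{e\in\cN(Q)}|v_e\cdot\xi|,
\]
where an empty maximum is zero. Choose $e\in\cN$ with $|e-\xi|\le\beta$. Then $b\cdot e>2\theta-2\beta\ge\theta$. By Lemma \ref{lem:conduct} the cube $Q$ is $e$-conducting, so $e\in\cN(Q)$. But $v_e\cdot\xi>\kappa-K\beta\ge\kappa/2$, which gives $b\cdot\xi>2$. This is a contradiction.

With the coefficients from the claim, put $v=\sum a_ev_e$ and $\sigma=\sum a_e\sigma^e_Q$. Then (1) and (2) hold. Properties (3) and (4) follow from \eqref{eq:div} and \eqref{eq:stable}.
\end{proof}

Fix $\varphi\in C_c^\infty(\R^N)$ with $0\le\varphi\le1$, equal to $1$ on $\{|z|\le3\}$ and supported in $\{|z|<4\}$. In the setting of Lemma \ref{lem:chord}, we slide a small bump from $x$ towards $y$:
\begin{equation}\label{eq:bump}
u_t(z)=\varphi\Big(\frac{z-x-trv}{\theta r}\Big),\qquad0\le t\le1.
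\end{equation}
The support of $u_t$ is within distance $6\theta r$ of $x+t(y-x)$, so $X\cap\supp u_t\subset2B\subset Q$. On $X$ we have
\begin{equation}\label{eq:ends}
1_{B(x,\theta r)}\le u_0\qquad\text{and}\qquad1_{B(y,\theta r)}\le u_1\le1_{B(y,6\theta r)}.
\end{equation}

\begin{lemma}\label{lem:transport}
For every $w\in C^\infty(\R^N)$ and $t\in[0,1]$,
\begin{equation}\label{eq:transport}
\Big|\frac d{dt}\int wu_t\,d\mu\Big|\le C_\theta\,r\int_{2B}|\nabla w|W_Q\,d\mu+C_\theta\sum_R\int_R\big(|w-\av w_R|+\eps|w|\big)W_Q\,d\mu,
\end{equation}
where the sum is over the cubes $R\in\cD_\eps(Q)$ that meet $\supp u_t$. Moreover, there is $\eps_0>0$ with $1/\eps_0\le C_\theta$ such that, if $\eps\le\eps_0$, then
\begin{equation}\label{eq:mass}
\int u_t\,d\mu\ge\mu(Q)/C_\theta\qquad\text{for all }t\in[0,1].
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial_tu_t=-r\,v\cdot\nabla u_t$, the product rule gives
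\[
\frac d{dt}\int wu_t\,d\mu=r\int u_t\,\sigma\cdot\nabla w\,d\mu-r\int\sigma\cdot\nabla(wu_t)\,d\mu+r\int w\,\nabla u_t\cdot(\sigma-v)\,d\mu.
\]
By Lemma \ref{lem:chord}(2), the first term is bounded by the first term on the right of \eqref{eq:transport}. By Lemma \ref{lem:chord}(3), the second is at most $C_\theta\eps\int|w|u_t\,d\mu$ in absolute value.

For the third term, write on each cube $R$
\[
w\nabla u_t=\av w_R\nabla u_t(z_R)+(w-\av w_R)\nabla u_t(z_R)+w\big(\nabla u_t-\nabla u_t(z_R)\big).
\]
We have $r|\nabla u_t|\le C_\theta$ everywhere, and $r|\nabla u_t-\nabla u_t(z_R)|\le C_\theta\eps$ on $R$. The first summand is constant on $R$, so by Lemma \ref{lem:chord}(4) it contributes at most $C_\theta\eps\int_R|w|\,d\mu$. By Lemma \ref{lem:chord}(2), the other two contribute at most $C_\theta\int_R|w-\av w_R|W_Q\,d\mu$ and $C_\theta\eps\int_R|w|W_Q\,d\mu$. As $W_Q\ge1$ on $Q$, this proves \eqref{eq:transport}.

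Now take $w=1$. Lemma \ref{lem:packing} gives $\int W_Q\,d\mu\le C_\theta\mu(Q)$, so
\[
\Big|\frac d{dt}\int u_t\,d\mu\Big|\le C_\theta\eps\mu(Q).
\]
By \eqref{eq:ends} and doubling, $\int u_0\,d\mu\ge\mu(Q)/C_\theta$. This gives \eqref{eq:mass} for small $\eps$.
\end{proof}

After decreasing $\eps_0$, we may also assume the following whenever $\eps\le\eps_0$: if $B$ has radius $r$ and $R\in\cD_\eps(Q(B))$, then $B_R$ has radius at most $\theta r/2$.

\section{Proof of Theorem \ref{thm:majorant}}\label{sec:proof}

\begin{remark}[Dependence on parameters]
The weight will depend on $\theta$ and on $\eps\le\eps_0$, which are chosen in this order at the end of the proof. To make this possible we construct it from three operators, each normalized by its own norm. The three bounds in \eqref{eq:weight} then involve no parameter, only $\theta$, and both parameters, respectively.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:majorant}]
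We proceed in four steps. In the first three, $r_0$ is fixed.

\medskip
\noindent\textbf{Step I:\ Construction of the weight:}
Unstable cubes receive fields of their own. Let $Q$ be unstable. For $R\in\cD_\eps(Q)$, apply Lemma \ref{lem:duality} on $B_Q$ to $\omega=1_R-\frac{\mu(R)}{\mu(Q)}1_Q$, and call the resulting field $\sigma_{Q,R}$. Put $G_Q=\sum_R|\sigma_{Q,R}|$. This function vanishes outside $\lambda B_Q$ and satisfies $\int G_Q^s\,d\mu\le C_\eps\mu(Q)$. For smooth $f$ and $R\in\cD_\eps(Q)$,
\begin{equation}\label{eq:G}
\mu(Q)\,|\av f_R-\av f_Q|\le C_\eps\,\ell(Q)\int G_Q|\nabla f|\,d\mu.
\end{equation}
For stable $Q$, put $G_Q=0$.

For $h\ge0$ define
\[
T_0h=\sup_B\av{h^\tau}_B^{1/\tau}1_B,\qquad T_1h=\sup_Q\av h_QW_Q,\qquad T_2h=\sup_Q\av h_QG_Q,
\]
where the first supremum is over all balls. These operators are monotone, positively homogeneous and countably subadditive. Since $\tau<s$, the maximal theorem shows that $T_0$ is bounded on $L^s(\mu)$, with a bound $L_0\le C$. By Lemmas \ref{lem:embedding} and \ref{lem:packing}, $T_1$ and $T_2$ are bounded on $L^s(\mu)$, with bounds $L_1\le C_\theta$ and $L_2\le C_\eps$. Put
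\[
T=\frac16\Big(\frac{T_0}{L_0}+\frac{T_1}{L_1}+\frac{T_2}{L_2}\Big),\qquad h=\sum_{j=0}^\infty T^jh_0.
\]
Then $h\ge h_0$, $\|h\|_s\le2\|h_0\|_s$, and $Th\le h$. With $A=6L_0\le C$, this gives for all balls $B$ and all cubes $Q$
\begin{equation}\label{eq:weight}
\av{h^\tau}_B^{1/\tau}\le A\essinf_Bh,\qquad\av h_QW_Q\le C_\theta h,\qquad\av h_QG_Q\le C_\eps h.
\end{equation}
The first bound says that $h^\tau\in A_1(\mu)$. It also gives $\av h_B\le A\essinf_Bh$, so the measure $\nu=h\mu$ is doubling and Lemma \ref{lem:average} applies on every ball.

\medskip
\noindent\textbf{Step II:\ The strategy, and the case of an unstable cube:}
Fix $f\in C_c^\infty(\R^N)$ and $\rho>0$, and put $g=|\nabla f|+\rho$. Let $\Gamma$ be the least constant such that
\begin{equation}\label{eq:Gamma}
\int_B|f-f_{B,\nu}|\,d\nu\le\Gamma r\int_{\Lambda B}g\,d\nu
\end{equation}
for all balls $B$ of radius $r\le r_0$. It is finite, since $\Gamma\le2\|\nabla f\|_\infty/\rho$.

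Fix such a ball $B=B(z,r)$, and put $Q=Q(B)$ and $J=\int_{\Lambda B}g\,d\nu$. We will find a number $c$ with
\begin{equation}\label{eq:goal}
\int_B|f-c|\,d\nu\le\big((C\theta+C_\theta\eps)\Gamma+C_\eps\big)\,rJ.
\end{equation}

First apply \eqref{eq:Gamma} and Lemma \ref{lem:average}, with $u=1_R$, on the balls $B_R$ for $R\in\cD_\eps(Q)$. Their radii are at most $C\eps r$. The dilates $\Lambda B_R$ lie in $\Lambda B$ by \eqref{eq:Lambda}, and they have overlap at most $C$ because the centers $z_R$ are $\ell(R)/C_1$-separated. Hence
\begin{equation}\label{eq:fine}
\sum_{R\in\cD_\eps(Q)}\int_R|f-\av f_R|\,d\nu\le C\eps\Gamma rJ.
\end{equation}

Suppose that $Q$ is unstable. Multiply \eqref{eq:G} by $\av h_Q$ and use the third bound in \eqref{eq:weight}. Since $G_Q$ vanishes outside $\Lambda B$, we get
\[
\nu(Q)\,|\av f_R-\av f_Q|\le C_\eps rJ\qquad\text{for all }R\in\cD_\eps(Q).
\]
As $B\subset Q$, this and \eqref{eq:fine} give \eqref{eq:goal} with $c=\av f_Q$.

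\medskip
\noindent\textbf{Step III:\ The case of a stable cube:}
Suppose that $Q$ is stable. Let $\{y_i\}$ be a maximal $\theta r$-separated subset of $B$, and put $B_i=B(y_i,\theta r)$. These balls cover $B$ and lie in $2B$. The dilates $6\Lambda B_i$ lie in $\Lambda B$ and have overlap at most $C$.

For each $i$, let $u^i_t$ be the bumps \eqref{eq:bump} for the points $x=z$ and $y=y_i$. By \eqref{eq:mass} we may define
\[
c_i(t)=\frac{\int fu^i_t\,d\mu}{\int u^i_t\,d\mu}.
\]
The function $u^i_0$ does not depend on $i$, so neither does $c:=c_i(0)$. We have
\begin{equation}\label{eq:split}
\int_B|f-c|\,d\nu\le\sum_i\int_{6B_i}|f-c_i(1)|\,d\nu+C\nu(Q)\max_i|c_i(1)-c_i(0)|.
\end{equation}
By \eqref{eq:ends}, $1_{B_i}\le u^i_1\le1_{6B_i}$ on $X$. So Lemma \ref{lem:average} applies on $6B_i$ with a factor at most $C$, independently of $\theta$. Together with \eqref{eq:Gamma}, this gives
\begin{equation}\label{eq:first}
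\sum_i\int_{6B_i}|f-c_i(1)|\,d\nu\le C\theta\Gamma r\sum_i\int_{6\Lambda B_i}g\,d\nu\le C\theta\Gamma rJ.
\end{equation}

To estimate the last term in \eqref{eq:split}, fix $i$ and $t_0\in[0,1]$, and put $w=f-c_i(t_0)$. Then
\begin{equation}\label{eq:cprime}
c_i'(t_0)\int u^i_{t_0}\,d\mu=\frac d{dt}\Big|_{t=t_0}\int wu^i_t\,d\mu.
\end{equation}
By \eqref{eq:mass} there is a point $x'\in X\cap\supp u^i_{t_0}$, and it lies in $2B$. The ball $B'=B(x',10\theta r)$ contains all cubes $R\in\cD_\eps(Q)$ that meet $\supp u^i_{t_0}$. Moreover $\Lambda B'\subset\Lambda B$, because $\Lambda\ge4$ and $\theta\le\frac1{20}$. By \eqref{eq:mass} and doubling, $\mu(B')\le C_\theta\int u^i_{t_0}\,d\mu$. Thus Lemma \ref{lem:average} and \eqref{eq:Gamma} give
\begin{equation}\label{eq:wbound}
\int_{B'}|w|\,d\nu\le C_\theta\Gamma rJ.
\end{equation}

Now multiply \eqref{eq:cprime} by $\av h_Q$ and apply \eqref{eq:mass} and \eqref{eq:transport}. The second bound in \eqref{eq:weight} lets us replace $\av h_QW_Q\,d\mu$ by $C_\theta\,d\nu$. Using \eqref{eq:fine} and \eqref{eq:wbound}, we obtain
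\begin{align*}
\nu(Q)\,|c_i'(t_0)|&\le C_\theta\Big(r\int_{2B}|\nabla f|\,d\nu+\sum_{R\in\cD_\eps(Q)}\int_R|f-\av f_R|\,d\nu+\eps\int_{B'}|w|\,d\nu\Big)\\
&\le C_\theta(1+\eps\Gamma)\,rJ.
\end{align*}
Integrate in $t_0$ and combine the result with \eqref{eq:split} and \eqref{eq:first}. This proves \eqref{eq:goal}.

\medskip
\noindent\textbf{Step IV:\ Absorption and passage to all scales:}
For every $c$ we have $\int_B|f-f_{B,\nu}|\,d\nu\le2\int_B|f-c|\,d\nu$. So \eqref{eq:goal} and the minimality of $\Gamma$ give
\[
\Gamma\le2(C\theta+C_\theta\eps)\Gamma+2C_\eps.
\]
Choose $\theta$ with $2C\theta\le\frac14$, and then $\eps\le\eps_0$ with $2C_\theta\eps\le\frac14$. These choices do not depend on $h_0$, $f$, $\rho$ or $r_0$. Since $\Gamma$ is finite, it follows that $\Gamma\le C$. Letting $\rho\to0$, we obtain
\begin{equation}\label{eq:final}
\inf_c\int_B|f-c|\,h\,d\mu\le Cr\int_{\Lambda B}|\nabla f|\,h\,d\mu
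\end{equation}
for all $f\in C_c^\infty(\R^N)$ and all balls of radius $r\le r_0$.

It remains to remove $r_0$. Let $h_n$ be the weight obtained with $r_0=n$. After passing to a subsequence, $h_n$ converges weakly in $L^s(\mu)$ to some $h$, with $h\ge h_0$ and $\|h\|_s\le2\|h_0\|_s$.

The first bound in \eqref{eq:weight} says that $\av{h_n^\tau}_B^{1/\tau}\le A\av{h_n}_E$ for all $E\subset B$ of positive measure. By weak lower semicontinuity this passes to $h$. So $h^\tau\in A_1(\mu)$, and $h\mu$ is doubling.

Inequality \eqref{eq:final} passes to $h$ as well, now for all balls. Indeed, for given $f$ and $B$ the optimal constants $c_n$ are bounded by $\|f\|_\infty$, so we may assume that they converge. Finally $X$ is quasiconvex, and Lemma \ref{lem:smooth} completes the proof.
\end{proof}

We now deduce the remaining results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (1). By \cite{KZ}, $\mu$ satisfies a $q$-Poincar\'e inequality for some $q\in(1,p)$. Apply Theorem \ref{thm:majorant} with $\tau=p'<q'$, taking for $h_0$ the indicator function of a ball. Then $u=h^{p'}$ satisfies (2).

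Assume (2), and put $h=u^{1/p'}$, $\nu=h\mu$ and $w=1/h$. Since $h^{p'}\in A_1(\mu)$, we have $\av{h^{p'}}_B\le C\av h_B^{p'}$ for every ball $B$. Hence
\[
\fint_Bw\,d\nu\,\Big(\fint_Bw^{1-p'}d\nu\Big)^{p-1}=\frac1{\av h_B}\Big(\frac{\av{h^{p'}}_B}{\av h_B}\Big)^{p-1}\le C,
\]
which is (3).

Assume (3), and let $\lambda$ be the dilation factor in the Poincar\'e inequality for $\nu$. Let $f$ be Lipschitz and let $B$ be a ball of radius $r$. For $x\in B$, telescoping over the balls $B(x,2^{1-j}r)$, $j\ge0$, gives
\[
|f(x)-f_{B,\nu}|\le Cr\,M_\nu(1_{3\lambda B}\Lip f)(x),
\]
where $M_\nu$ is the maximal operator of $\nu$. Since $w\in A_p(\nu)$, this operator is bounded on $L^p(w\nu)=L^p(\mu)$ by Muckenhoupt's theorem for doubling measures \cite[Chapter I]{ST}. Taking $L^p(\mu)$ norms over $B$ gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
Conditions (1) and (2) are equivalent by Theorem \ref{thm:main}. Conditions (2) and (3) are equivalent by \cite[Theorem 1.1]{KL}.
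\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vector}]
Let $h_0\ge0$ with $\|h_0\|_{p'}=1$. Apply Theorem \ref{thm:majorant} with $q=p$ and $\tau=(1+p')/2$, and put $\nu=h\mu$. Since $\av h_B\le C\essinf_Bh$, the mean oscillation of a function on a ball with respect to $\mu$ is at most $C$ times its mean oscillation with respect to $\nu$. By the $1$-Poincar\'e inequality for $\nu$, with dilation factor $\Lambda$,
\begin{align*}
\sum_j\frac1{r_j}\int_{B_j}h_0\,d\mu\fint_{B_j}|f_j-c_j|\,d\mu
&\le C\sum_j\int_{\Lambda B_j}\Lip f_j\,d\nu\\
&\le C\|h\|_{p'}\Big\|\sum_j1_{\Lambda B_j}\Lip f_j\Big\|_p.
\end{align*}
Use $\|h\|_{p'}\le2$ and take the supremum over $h_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:UR}]
Apply Section \ref{sec:flows} with $q=\max\{p,2\}$, the given $r_0$, $\theta=\min\{\delta/6,1/20\}$, and the largest admissible $\eps\le\eps_0$. Let $B=B(z,r)$ with $r\le r_0$. If $Q(B)$ is stable, then \eqref{eq:mass} with $t=\frac12$ shows that $\dist(\frac{x+y}2,X)\le6\theta r$ for all $x,y\in B$.

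So each point of $\mathcal B_\delta$ with $r\le r_0$ lies in $Q\times[\ell(Q)/C,\ell(Q)]$ for some unstable cube $Q$. This set has measure at most $C\mu(Q)$ with respect to $d\mu\,dr/r$. The cubes of the first generation that meet $B(x_0,r_0)$ have total measure at most $C\mu(B(x_0,r_0))$. The estimate now follows from Lemma \ref{lem:packing}.

For Ahlfors regular sets this estimate, for all $\delta>0$, is the local convexity condition of David and Semmes. They proved that it is equivalent to uniform rectifiability \cite[Part I, Chapter 2]{DS}.
\end{proof}

\appendix
\section{Explicit examples}\label{app:examples}

Let $d\ge2$ and let $\mathbf n=(n_k)$ be a sequence of odd integers $n_k\ge3$. Start with $[0,1]^d$. At step $k$, divide each remaining cube into $n_k^d$ equal subcubes and discard the central one. The limit is the {\sc Sierpi\'nski sponge} $S_{\mathbf n}$. Its Lebesgue measure is $\prod(1-n_k^{-d})$, which is positive exactly when $\sum n_k^{-d}<\infty$. Write $\mathcal L$ for Lebesgue measure restricted to $S_{\mathbf n}$.

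\begin{theorem}\label{thm:sponge}
Suppose that $\sum n_k^{-d}<\infty$, and let $1<\tau<\infty$. There is a weight $h$ on $S_{\mathbf n}$ with $h^\tau\in A_1(\mathcal L)$ such that $h\mathcal L$ is doubling and satisfies a $1$-Poincar\'e inequality.
\end{theorem}

\begin{proof}
By \cite{MTW} for $d=2$ and \cite{EG1} for all $d$, the measure $\mathcal L$ is doubling and satisfies a $p$-Poincar\'e inequality for every $p>1$. Apply Theorem \ref{thm:main} with $p=\tau'$.
\end{proof}

The same proof applies to the sets of \cite{EG1}, which are formed by removing a uniformly sparse collection of co-uniform domains with $\sum n_k^{-d}<\infty$. Once a weight is allowed, neither the small projections nor the stronger condition $\sum n_k^{1-d}<\infty$ of \cite{EG2} is needed.

If $d=2$ and $n_k=2k+1$, then the weight in Theorem \ref{thm:sponge} must be unbounded. It is essentially bounded below by a positive constant, so otherwise $\mathcal L$ itself would satisfy a $1$-Poincar\'e inequality, contrary to \cite{MTW}.

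\begin{remark}[Non-Euclidean spaces]
For each $p_0>1$, Schioppa \cite{Sc} constructed complete doubling spaces $(Y,\mu)$ such that $Y$ and all of its blow-ups satisfy a $p$-Poincar\'e inequality exactly when $p>p_0$. Suppose that a doubling measure $h\mu$ on $Y$ satisfied a $1$-Poincar\'e inequality. At a Lebesgue point where $h$ is positive, the measures $h\mu$ and $\mu$ have the same normalized blow-ups. Those of $h\mu$ satisfy a $1$-Poincar\'e inequality by \cite[Theorem 3]{Ke}, which is a contradiction. So Theorem \ref{thm:main} fails on $Y$. We do not know whether it holds for closed subsets of the Heisenberg group.
\end{remark}

\end{document}
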